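\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\Lp}{\mathcal L}
\newcommand{\Tb}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Escape Rates and Survival Probabilities for the Lorentz Gas with Infinite Horizon}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a planar periodic Lorentz gas with corridors in at least two directions, and remove particles as they leave a region of size $L$. For large bounded convex regions, and for wide slabs crossed by every corridor, we prove that the survival probability is asymptotic to $c_Le^{-\gamma_Lt}$ in continuous time, and that $\gamma_L=(\lambda\log L+b+o(1))/L^2$. Here $\lambda$ is the principal Dirichlet eigenvalue of the superdiffusion operator, and $b$ is given by an explicit nonlocal quadratic form. In a slab parallel to a corridor the survival probability decays instead like $1/t$, with an explicit constant. These results answer a question of Dettmann.
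\end{abstract}

The subject of this paper is the escape of particles from a large piece of a periodic Lorentz gas. Particles are spread uniformly over a region of size $L$, follow billiard trajectories, and are removed when they leave. One would like to know how the fraction $P_L(t)$ remaining at time $t$ decays and, if the decay is exponential, how its rate $\gamma_L$ depends on $L$. When free paths are bounded the gas is diffusive, and Gaspard and Nicolis \cite{GN} proposed that $L^2\gamma_L$ tends to the principal Dirichlet eigenvalue of the diffusion operator. When the horizon is infinite, so is the diffusion coefficient, and their formula has no meaning. To determine the dependence on $t$ and on $L$ in this case is Open Problem 7 in Dettmann's survey \cite{D}.

We solve this problem for planar tables with two nonparallel corridors, the standard nondegeneracy condition in this subject. In a bounded convex region, or in a slab crossed by all corridors, the decay is purely exponential to leading order, and we find the first two terms of $\gamma_L$. The second term matters, since it is smaller than the first by only a factor $\log L$. It is also of a different nature. Flights of length comparable to $L$ contribute to it, so it is not the eigenvalue of a diffusion equation with a corrected coefficient. In a slab parallel to a corridor the escape rate is zero, and we find the exact power law.

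Our starting point is the idea of Demers, Wright and Young \cite{DWY} that escape should be studied on a Markov extension which {\it respects the hole}, so that the hole is a union of states. Their holes are small, and their spectral argument needs orbits from the base of the tower to avoid the hole for a long time. Our hole is everything outside the region, and some orbits enter it at once. On the other hand it is a union of lattice cells, so a single extension respects it for every $L$. We refine that extension to one with independent symbols. The cells visited then form a random walk, with no approximation, and its principal eigenvalue can be found by Fourier analysis. Smallness of the escape rate takes over the role of smallness of the hole when we return to continuous time.

Superdiffusion at scale $\sqrt{t\log t}$ was found by Bleher \cite{B} and proved by Sz\'asz and Varj\'u \cite{SV}. Chernov and Dolgopyat \cite{CD} proved the invariance principle. That result governs survival for $t$ of order $L^2/\log L$, and so it suggests the first term of $\gamma_L$. It does not reach the limit $t\to\infty$ at fixed $L$, and it cannot detect the second term. P\`ene and Terhesiu \cite{PT} expanded the leading eigenvalue of the twisted transfer operator up to a remainder $O(|\xi|^2)$; we need to identify the term of that order. Logarithmic corrections and slabs have been studied numerically in \cite{CGLS,LL}. For random walks in an interval, first order results of our type go back to Mogul'skii \cite{Mo}.

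Rigorous work on dispersing billiards with holes includes small holes in the torus with finite horizon \cite{DWY,Ca} and with infinite horizon \cite{De}, large holes that open only rarely \cite{DL}, and density profiles in finite horizon tubes \cite{DN}. These papers do not determine the escape rate of a large sample with infinite horizon. A $1/t$ law caused by a family of non-hyperbolic orbits was computed for the stadium in \cite{DG}.

Several of our tools are borrowed. The passage to independent symbols is due to Zweim\"uller \cite{Z} and Korepanov \cite{K}, and the estimate on pairs of long flights to Sz\'asz and Varj\'u \cite{SV}. The treatment of continuous time follows Lalley's renewal method \cite{La}, together with standard arguments of Sinai and Ruelle found in \cite{PP}.

\medskip
The theorems are stated in Sect.~1. The extension is built in Sect.~2, and the steps of the resulting walk are analyzed in Sect.~3. Results on escape in the extension are formulated in Sect.~4 and proved in Sect.~5. In Sect.~6 we return to the billiard.

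%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Formulation of Results}

\subsection{Basic definitions}

Let $O_1,\dots,O_k\subset\R^2$ be compact convex sets with $C^3$ boundaries of strictly positive curvature, such that the scatterers $O_i+z$, $z\in\Z^2$, are pairwise disjoint. The table on the torus is denoted by $\Tb$, its area by $|\Tb|$, and its perimeter by $|\partial\Tb|$. The particle has unit speed. Let $f:M\to M$ be the collision map of $\Tb$, with the usual coordinates $(r,\vartheta)$ and invariant probability $d\nu=(2|\partial\Tb|)^{-1}\cos\vartheta\,dr\,d\vartheta$.

A particle leaving $O_i$ in state $x\in M$ next hits some $O_j+\kappa(x)$, after a time $\tau(x)\ge\tau_{\min}>0$. The difference $\tau-|\kappa|$ is bounded, and $\bar\tau:=\int\tau\,d\nu=\pi|\Tb|/|\partial\Tb|$. By time reversal, $\kappa$ and $-\kappa$ have the same law.

A {\it corridor} is a maximal open strip of positive width that meets no scatterer. There are finitely many modulo $\Z^2$, and sums over $c$ run over these. Let $d_c$ be the width of $c$, let $e_c$ be a unit vector along it, and let $\ell_c$ be the length of the primitive lattice vector parallel to $e_c$. Put
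\[
\alpha_c=\frac{\ell_cd_c^2}{\pi|\Tb|},\qquad \D=\sum_c\alpha_c\,e_c\otimes e_c .
\]
This is the superdiffusion matrix. Let $\Sigma_r$ be the covariance matrix in the central limit theorem for the bounded observable $\kappa1_{\{|\kappa|\le r\}}$. We will show that the limit
\begin{equation}\label{B}
B=\lim_{r\to\infty}\Big(\frac{\Sigma_r}{2\bar\tau}-\D\log r\Big)
\end{equation}
exists. It is the finite part of the divergent diffusion matrix. With $\gamma_E$ denoting Euler's constant, define
\begin{equation}\label{Psi}
\Psi(\xi)=\xi\cdot B\xi+\sum_c\alpha_c(e_c\cdot\xi)^2\Big(\frac32-\gamma_E-\log|e_c\cdot\xi|\Big).
\end{equation}
This function is continuous, and
\begin{equation}\label{hom}
L^2\Psi(\xi/L)=(\xi\cdot\D\xi)\log L+\Psi(\xi).
\end{equation}

\subsection{Setting of the problem}

Let $V$ be either $\R^2$ or a line spanned by a lattice vector. Let $d=\dim V$, let $\Pi$ be the orthogonal projection onto $V$, and let $\Omega\subset V$ be a bounded open convex set containing $0$. Points of the lattice $\Pi\Z^2$ are called {\it sites}, and $O_i+z$ has site $\Pi z$. The {\it sample of size $L$} consists of the scatterers whose sites lie in the finite set
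\[
D_L=\Pi\Z^2\cap L\Omega .
\]
We consider two types of samples.

\smallskip\noindent
{\it Bounded samples.} Here $V=\R^2$.

\smallskip\noindent
{\it Transversal slabs.} Here $d=1$, and no corridor is parallel to $\ker\Pi$. Points that differ by a lattice translation along the slab are identified.

\smallskip
For $(x,z)\in M\times D_L$, let $\Theta(x,z)$ be the time from this collision to the last one that precedes the first collision outside the sample. The initial distribution $\eta_L$ is normalized Liouville measure on the flights that join two scatterers of the sample. That is, $\eta_L$ is proportional to $d\nu\,du$ on
\[
\{(x,z,u):\ z\in D_L,\ z+\Pi\kappa(x)\in D_L,\ 0\le u<\tau(x)\}.
\]
The {\it lifetime} of such a point is $\Theta(x,z)-u$. The {\it survival probability} $P_L(t)$ is the $\eta_L$-measure of the points with lifetime greater than $t$. Absorption at a wall is treated in Corollary \ref{wall}.

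\subsection{Statement of results}

\noindent{\bf Standing hypotheses:} {\it The table has two nonparallel corridors, so that $\D$ is positive definite. In Theorems 1 and 2 and Corollary \ref{wall}, the sample is bounded or is a transversal slab.}

\begin{thm}{\bf (Exponential law).}
For every sufficiently large $L$ there are $\gamma_L>0$ and $c_L>0$ such that
\[
\lim_{t\to\infty}e^{\gamma_Lt}P_L(t)=c_L .
\]
\end{thm}

Let $\lambda$ be the smallest Dirichlet eigenvalue of $-\operatorname{div}(\Pi\D\nabla)$ in $\Omega$. Let $\phi$ be its positive eigenfunction, normalized in $L^2$ and extended by zero, and let $\hat\phi(\xi)=\int_Ve^{-i\xi\cdot x}\phi(x)\,dx$.

\begin{thm}{\bf (Size dependence of the escape rate).}
The limit \eqref{B} exists, and as $L\to\infty$,
\[
\gamma_L=\frac{\lambda\log L+b+o(1)}{L^2},\qquad\text{where}\quad
b=\frac1{(2\pi)^d}\int_V\Psi(\xi)\,|\hat\phi(\xi)|^2\,d\xi .
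\]
\end{thm}

The logarithmic part of $\Psi$ is the symbol of a nonlocal operator, related to the logarithmic Laplacian of \cite{CW}. The expansion does not depend on the details of the absorption.

\begin{corollary}\label{wall}
Start the particle in $\Pi^{-1}(L\Omega)$ with a density, relative to Liouville measure, that is bounded away from $0$ and $\infty$. Let $\tilde P_L(t)$ be the probability that it stays in this region up to time $t$. Then the upper and lower limits of $-t^{-1}\log\tilde P_L(t)$ as $t\to\infty$ are both $(\lambda\log L+b+o(1))/L^2$.
\end{corollary}

\noindent{\bf Example.} For a transversal slab of width $L$ and unit normal $n$, Theorem 2 gives
\begin{equation}\label{slab}
\gamma_L=\Psi\Big(\frac{\pi n}L\Big)+\frac{\pi^2\,n\cdot\D n}{L^2}
\Big(\operatorname{Ci}(\pi)-\frac{\operatorname{Si}(\pi)}\pi\Big)+o(L^{-2});
\end{equation}
see Sect.~6.2. The constant in parentheses is about $-0.516$. Thus evaluating the dispersion relation $\Psi$ at the lowest Dirichlet wave number gives the wrong second term.

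\medskip
Our last result concerns slabs that are not transversal. No assumption on their width is needed.

\begin{thm}{\bf (Slabs parallel to a corridor).}
Let $S$ be an open strip parallel to a corridor, and let $a_S$ be its free area per unit length. Let $\delta_1,\dots,\delta_m$ be the widths of its intersections with the corridors in the plane that are parallel to it. Start the particle with normalized Liouville measure on one period of $S$, and let $P_S(t)$ be the probability that it stays in $S$ up to time $t$. Then
\[
\lim_{t\to\infty}tP_S(t)=\frac{\delta_1^2+\dots+\delta_m^2}{\pi a_S}.
\]
\end{thm}

We do not treat tables whose corridors are all parallel, or slabs of irrational slope.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Relevant Structures of the Closed Billiard}

Throughout, $C$ and $c$ denote positive constants. They are independent of $L$ unless we say otherwise.

\subsection{Long flights}

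We use two known facts.

\begin{itemize}
\item[\bf (G1)] (\cite{B,SV}) A sufficiently long collision-free segment lies in one corridor, apart from a piece of length at most $C$ at each end.
\item[\bf (G2)] For every $A>0$ there is $C_A$ such that for $n\ge2$,
\[
\nu\big(|\kappa|\ge n,\ |\kappa\circ f^j|\ge|\kappa|^{9/10}\text{ for some }1\le|j|\le A\log|\kappa|\big)\le C_An^{-2-1/45}.
\]
\end{itemize}
The second comes from \cite[Lemma 16]{SV}. In the form recorded in \cite[Sect.~3]{MPT}, that lemma bounds $\nu(|\kappa|_\infty=p,\ |\kappa|_\infty\circ f^j\ge p^{4/5})$ by $C_Ap^{-3-2/45}$ for $1\le|j|\le A\log p$. Summing over $j$ and $p$ gives (G2).

By (G1), each long flight follows some corridor $c$ in one of the directions $\pm e_c$. Let $F_c^\pm\subset M$ be the corresponding sets. On them $\kappa=\pm|\kappa|e_c+O(1)$. The next lemma is well known (cf.\ \cite{SV,PT}); we include the computation in order to fix the constant.

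\begin{lemma}\label{tail}
$\nu(F_c^\pm\cap\{|\kappa|>t\})=\bar\tau\alpha_c/(2t^2)+O(t^{-3})$.
\end{lemma}

\begin{proof}
Up to the factor $(2|\partial\Tb|)^{-1}$, $\nu$ is the invariant measure $\sin\vartheta'\,dy\,d\vartheta'$ on oriented lines, where $y$ is arclength on a transversal and $\vartheta'$ is the angle with it. Take as transversal the boundary line through which the flight enters $c$. There are two such lines, each of period $\ell_c$. By (G1), a crossing at a small angle $\vartheta'$ belongs to a flight with $|\kappa|=d_c/\sin\vartheta'+O(1)$. The measure in question is therefore
\[
\frac{2\ell_c}{2|\partial\Tb|}\int_0^{d_c/t+O(t^{-2})}\sin\vartheta'\,d\vartheta'
=\frac{\ell_cd_c^2}{2|\partial\Tb|t^2}+O(t^{-3}).\qedhere
\]
\end{proof}

\subsection{Generalized horseshoes (review)}

Chernov \cite{C} extended Young's construction \cite{Y} to infinite horizon. We state its outcome in symbolic form; for the constancy of $\kappa$ in (H1) see also \cite{SV} and \cite[Sect.~2]{MPT}.

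There is a set $\Lambda$, contained in a small rectangle of $M$, which is the product of a family $\Gamma^s$ of stable curves and a family $\Gamma^u$ of unstable curves. Each curve of one family meets each curve of the other exactly once. The curves of $\Gamma^s$ are decreasing, and forward iterates of $f$ are continuous on them and contract them exponentially. The curves of $\Gamma^u$ are increasing and have the same property in backward time. There are a countable set $I$, return times $R_i$ for $i\in I$, a coding map $I^\Z\to\Lambda$, an ergodic shift-invariant probability $m$ on $I^\Z$, and $\theta\in(0,1)$, with the following properties. Here $R$ is the return time of the symbol in position $0$.

\begin{itemize}
\item[\bf (H1)] The coding intertwines the shift with $f^R$. The symbol in position $0$ determines the scatterers in the plane that are hit at times $0,\dots,R$.
\item[\bf (H2)] Sequences with the same future (positions $\ge0$) code points on one curve of $\Gamma^s$. Sequences with the same past (positions $<0$) code points on one curve of $\Gamma^u$. If two sequences agree in positions $-n,\dots,n$, then the $j$th iterates of their points are within $C\theta^n(\theta^j+\theta^{R-j})$ for $0\le j\le R$.
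\item[\bf (H3)] The one-sided shift, with the marginal of $m$, is a Gibbs--Markov map with full branches, and $R$ has an exponential moment.
\item[\bf (H4)] $\nu$ is the normalization of $\sum_{j\ge0}f^j_*(m|_{\{R>j\}})$, where $m$ is carried to $\Lambda$ by the coding.
\end{itemize}

\subsection{An extension with independent symbols}

\begin{proposition}\label{ext}
There are a countable set $\A$ with a probability vector $(p_a)$, all $p_a>0$, a function $R:\A\to\N$ with an exponential moment, and a map $\omega\mapsto x_\omega$ from $\A^\Z$ to $\Lambda$, with the following properties. Let $\sigma$ be the shift, $\PP=p^\Z$, $R=R(\omega_0)$ and $\bar R=\E R$.
\begin{itemize}
\item[(a)] $x_{\sigma\omega}=f^Rx_\omega$, and for $0\le j<R$ the vector $\kappa_j:=\kappa(f^jx_\omega)$ depends only on $\omega_0$.
\item[(b)] $\int g\,d\nu=\bar R^{-1}\,\E\sum_{j<R}g(f^jx_\omega)$ for all $g\in L^1(\nu)$.
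\item[(c)] If $\omega$ and $\omega'$ agree in positions $-n,\dots,n$, where $n\ge0$, then
\[
\sum_{j<R}|\tau(f^jx_\omega)-\tau(f^jx_{\omega'})|\le C\theta^n .
\]
\item[(d)] Sequences with the same future give points on one curve of $\Gamma^s$, and sequences with the same past give points on one curve of $\Gamma^u$.
\end{itemize}
\end{proposition}

\begin{proof}
We use the following result \cite[Sects.~4.1--4.2]{K}; see also \cite{Z}. Under (H3) there is a probability $p$ on the nonempty finite words over $I$ such that the concatenation of independent $p$-distributed words has the one-sided marginal of $m$ as its law, and such that the sum $R(a)$ of the return times in the word $a$ has an exponential moment.

Let $\A$ be the support of $p$. Given $\omega\in\A^\Z$, concatenate its words so that $\omega_0$ begins at position $0$, and let $x_\omega$ be the coded point. Parts (a) and (d) are immediate. Part (c) follows from (H2), because $\tau$ is the distance between consecutive collision points.

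For (b), shift the concatenated sequence by $0,1,\dots,|\omega_0|-1$ places and sum the resulting measures. After normalization this is a shift-invariant probability on $I^\Z$ whose one-sided marginal is absolutely continuous with respect to that of $m$. By ergodicity the marginals coincide, and by invariance so do the measures. Now apply (H4).
\end{proof}

We call the elements of $\A$ {\it blocks}. By (a), a block and its initial site determine which of its collisions lie outside $D_L$. So the extension of $\A^\Z$ by the sites respects the hole in the sense of \cite{DWY}, for all $L$ at once.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Displacement during One Block}

For a block put
\[
X=\sum_{j<R}\kappa_j,\qquad Y=\max_{j<R}|\kappa_j|,\qquad W=1+\sum_{j<R}|\kappa_j|-Y,\qquad Z=Y+W,
\]
and let $T(\omega)=\sum_{j<R}\tau(f^jx_\omega)$ be its duration. By Proposition \ref{ext}(b), $\E X=0$ and $\bar T:=\E T=\bar R\bar\tau$. Splitting the block at its largest step, we see that
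\begin{equation}\label{near}
\text{every partial sum of the $\kappa_j$ is within $W$ of $0$ or of $X$.}
\end{equation}

\subsection{A block contains only one long flight}

\begin{lemma}\label{mom}
With $\eps=1/50$ we have $\E[Z^{1+\eps}W]<\infty$. Moreover $\PP(Z>t)\le Ct^{-2}$.
\end{lemma}

\begin{proof}
We have $W\le Z\le1+RY$, so the event $Y<2$ makes a finite contribution. For $n=2,4,8,\dots$ consider the event $n\le Y<2n$. Its probability is at most $\bar R\,\nu(|\kappa|\ge n)\le Cn^{-2}$, by Proposition \ref{ext}(b) and Lemma \ref{tail}. Choose $A$ so that $\E[R^3;R>A\log n]\le Cn^{-4}$, and split the event into three parts.

The part where $R>A\log n$ contributes at most $Cn^{2+\eps-4}$ to the expectation. The part where $R\le A\log n$ and all steps other than the largest are less than $Y^{9/10}$ contributes at most $Cn^{-2}n^{1+\eps}n^{9/10}\log n$. On the remaining part, the collision that begins the largest step lies in the set in (G2). This part has probability at most $Cn^{-2-1/45}$, so it contributes at most $Cn^{\eps-1/45}\log^3n$.

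All three bounds are summable over dyadic $n$. In particular $\E W^2<\infty$, and the tail bound for $Z=Y+W$ follows.
\end{proof}

\subsection{The characteristic function}

\begin{proposition}\label{symbol}
The limit \eqref{B} exists, and $\psi(\xi):=1-\E e^{i\xi\cdot X}$ satisfies
\[
\psi(\xi)=\bar T\,\Psi(\xi)+o(|\xi|^2)\qquad(\xi\to0).
\]
\end{proposition}

\begin{proof}
Let $h(y)=1-e^{iy}+iy$, so that $\psi(\xi)=\E h(\xi\cdot X)$. The identity
\[
h(y+y')-h(y)-h(y')=-(1-e^{iy})(1-e^{iy'})
\]
shows that $h(\xi\cdot X)-\sum_jh(\xi\cdot\kappa_j)$ is bounded in modulus by
\[
|\xi|^2\sum_{i<j}|\kappa_i||\kappa_j|\le|\xi|^2ZW .
\]
It also shows that for each block this difference equals $\sum_{i<j}(\xi\cdot\kappa_i)(\xi\cdot\kappa_j)+o(|\xi|^2)$. Let $G$ be the symmetric part of $\E\sum_{i<j}\kappa_i\otimes\kappa_j$, which is finite by Lemma \ref{mom}. Dominated convergence, Proposition \ref{ext}(b) and the symmetry of $\kappa$ give
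\begin{equation}\label{s1}
\psi(\xi)=\bar R\int(1-\cos\xi\cdot\kappa)\,d\nu+\xi\cdot G\xi+o(|\xi|^2).
\end{equation}

Fix a large $r$. The part $|\kappa|\le r$ of the integral is $\frac12\int_{|\kappa|\le r}(\xi\cdot\kappa)^2d\nu+O_r(|\xi|^4)$. In the part $|\kappa|>r$, replace $\kappa$ by $\pm|\kappa|e_c$ on $F_c^\pm$. The error is at most $C|\xi|^2\int_{|\kappa|>r}|\kappa|\,d\nu=O(|\xi|^2/r)$. Next replace the law of $|\kappa|$ on $F_c^\pm$ by $\bar\tau\alpha_ct^{-3}dt$. By Lemma \ref{tail} and integration by parts, the error is again $O(|\xi|^2/r)$. Finally,
\[
2\int_r^\infty\frac{1-\cos ty}{t^3}\,dt=y^2\Big(\frac32-\gamma_E-\log(r|y|)\Big)+O(r^2y^4).
\]
Write $\Psi_*(\xi)$ for the sum over $c$ in \eqref{Psi}, and put $B_r=(2\bar\tau)^{-1}\int_{|\kappa|\le r}\kappa\otimes\kappa\,d\nu-\D\log r$. We have shown that
\begin{equation}\label{s2}
\frac1{\bar\tau}\int(1-\cos\xi\cdot\kappa)\,d\nu=\xi\cdot B_r\xi+\Psi_*(\xi)+O(|\xi|^2/r)+O_r(|\xi|^4).
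\end{equation}
Comparing two values of $r$ and letting $\xi\to0$ shows that $B_r$ converges to some $B_\infty$. By \eqref{s1} and \eqref{s2}, the expansion in the proposition holds with $B_\infty+G/\bar T$ in place of $B$.

To identify this matrix, let $X_r=\sum_j\kappa_j1_{\{|\kappa_j|\le r\}}$. It has mean zero and finite variance, and different blocks are independent. The central limit theorem for regenerative sums therefore gives
\[
\Sigma_r=\frac{\E[X_r\otimes X_r]}{\bar R}=\int_{|\kappa|\le r}\kappa\otimes\kappa\,d\nu+\frac{2G}{\bar R}+o(1),
\]
where the last step is again dominated convergence. So the limit \eqref{B} exists and equals $B_\infty+G/\bar T$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Escape Dynamics on the Extension}

In this section and the next we write $X$ for $\Pi X$ and restrict $\psi$ and $\Psi$ to $V$. Flights within a bounded sample or a transversal slab have length at most $C_1L$; for slabs this follows from (G1). Hence the part of a block spent in the sample lasts at most $C_1LR$.

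\subsection{The killed walk}

A block is {\it allowed} at the site $z$ if $z+\Pi(\kappa_0+\dots+\kappa_{j-1})\in D_L$ for all $0\le j\le R$. No block is allowed at a site outside $D_L$. Define a nonnegative matrix on $D_L$ by
\[
Qu(z)=\E[u(z+X);\ \omega_0\text{ is allowed at }z].
\]
By a {\it class} we mean a communicating class of $Q$.

Let $\Gamma$ be the group generated by the values of $X$. By Proposition \ref{symbol}, $\re\psi(\xi)>0$ for small $\xi\ne0$, so $\Gamma$ has finite index in $\Pi\Z^2$. The walk stays in one coset of $\Gamma$. We treat the cosets separately, so we do not need to know that there is only one.

\begin{proposition}\label{walk}
For large $L$, each coset of $\Gamma$ contains a class $\C$, called principal, which includes all sites of that coset in $D_L$ at distance more than $C$ from $\partial(L\Omega)$. The spectral radius $1-\mu_\C$ of $Q|_\C$ satisfies
\[
\mu_\C=\bar T\,\frac{\lambda\log L+b+o(1)}{L^2}.
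\]
The probability of remaining for $n$ blocks in any other class is at most $C(1-c)^n$.
\end{proposition}

\subsection{Continuous time}

Given $(\omega,z)$, let $z_n=z+X(\omega_0)+\dots+X(\omega_{n-1})$. Let $N\le\infty$ be the first $n$ such that $\omega_n$ is not allowed at $z_n$; it is finite almost surely. Let $T(\omega,z)$ be the part of $\Theta(x_\omega,z)$ that is spent in the block $\omega_0$. It equals $T(\omega)$ if that block is allowed, and
\[
\Theta(x_\omega,z)=\sum_{n=0}^NT(\sigma^n\omega,z_n).
\]

We remove the dependence on the past by Sinai's method. Fix a block $a_*$, and let $\omega^*$ be $\omega$ with every block in its past replaced by $a_*$. Put
\[
\chi(\omega,z)=\sum_{n=0}^N\big[T(\sigma^n\omega,z_n)-T(\sigma^n(\omega^*),z_n)\big].
\]
By Proposition \ref{ext}(c), the $n$th term is $O(\theta^n)$. Splitting the sum at $n$ shows that $\chi$ changes by $O(\theta^n)$ when $\omega$ is changed outside positions $-2n,\dots,2n$.

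Define $T^+(\omega,z)=T(\omega^*,z)+\chi(\sigma(\omega^*),z_1)$ if $\omega_0$ is allowed at $z$, and $T^+(\omega,z)=T(\omega^*,z)$ otherwise. This function depends only on $z$ and the future of $\omega$, and $|T^+|\le C_1LR+C$. Directly from the definitions,
\begin{align}
T(\omega)&=T^+(\omega,z)+\chi(\omega,z)-\chi(\sigma\omega,z_1)\quad\text{if $\omega_0$ is allowed at $z$},\label{cob}\\
\Theta(x_\omega,z)&=\chi(\omega,z)+\sum_{n=0}^NT^+(\sigma^n\omega,z_n)\quad\text{if }N<\infty.\label{life}
\end{align}

Give the space of futures $\A^\N$ the metric $\theta^{n/2}$, where $n$ is the first position of disagreement. Let $\B$ be the Banach space of bounded Lipschitz functions on $\A^\N\times D_L$, and set
\[
\Lp_sg(\omega,z')=\sum_{(a,z)}p_a\,e^{sT^+(a\omega,z)}g(a\omega,z).
\]
The sum is over the pairs with $a$ allowed at $z$ and $z+X(a)=z'$. Since $R$ has an exponential moment, $\Lp_s$ is an analytic family of bounded operators on $\B$ for $\re s<c/L$.

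\begin{proposition}\label{op}
For large $L$ there are a number $\gamma_L>0$ and a principal class $\C$ such that the following hold.
\begin{itemize}
\item[(a)] $\gamma_L=\mu_\C/\bar T+O(L^{-12/5})$.
\item[(b)] The series $\sum_n\Lp_s^n=(1-\Lp_s)^{-1}$ converges for $\re s<\gamma_L$. Its sum extends analytically across the line $\re s=\gamma_L$, except for a simple pole at $\gamma_L$.
\item[(c)] If $g\in\B$ is nonnegative and is bounded away from $0$ at some site of $\C$, then $(1-\Lp_s)^{-1}g\to\infty$ uniformly on $\A^\N\times\C$ as $s\uparrow\gamma_L$.
\end{itemize}
\end{proposition}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proofs of Results on the Extension}

\subsection{Proof of Proposition \ref{walk}}

The numbers $\lambda$ and $b$ are unchanged by a linear change of coordinates in $V$, provided $\Omega$, $\D$ and $\Psi$ are transformed accordingly. So we may take $\Gamma=\Z^d$. We write $q(\xi)=\xi\cdot\D\xi$ and work in one coset.

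\step{A. The classes.}
Since $X$ has mean zero and its values span $V$, there is a finite set of blocks whose displacements contain $0$ in the interior of their convex hull. It follows that the semigroup generated by the values of $X$ is all of $\Z^d$. Fix words of blocks whose displacements are the basis vectors and their negatives.

By convexity, two sites of the coset at distance more than a suitable $C$ from the boundary are joined by a concatenation of these words that stays inside $L\Omega$. This gives the principal class. From a site within $C$ of the boundary, repeating one block of the finite set a bounded number of times takes the walk across a supporting line of $L\Omega$. This proves the last assertion of the proposition.

Let $1-\mu$ be the spectral radius of $Q$ on the whole coset. It remains to prove the expansion for $\mu$, since this forces $\mu=\mu_\C$ for large $L$.

\step{B. A crude bound.}
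Let $n=\lfloor L^2/\log L\rfloor$. By Proposition \ref{symbol} and \eqref{hom}, $n\psi(\xi/L)\to\bar Tq(\xi)$. By Skorokhod's limit theorem for random walks \cite[Theorem 16.14]{Ka}, the first $n$ steps of the walk, divided by $L$, converge to a nondegenerate Brownian motion. By Lemma \ref{mom}, the largest value of $Z/L$ among these $n$ blocks tends to $0$ in probability.

Let $J$ be a small closed ball about $0$. Uniformly over starting sites in $LJ$, the walk then has probability at least $c$ of surviving $n$ blocks and ending in $LJ$. Thus $Q^n1_{LJ}\ge c1_{LJ}$, and
\begin{equation}\label{crude}
\mu\le CL^{-2}\log L .
\end{equation}

\step{C. Interpolation of the eigenvector.}
Let $u\ge0$ satisfy $Qu=(1-\mu)u$, and extend it by zero. At every site of the coset,
\begin{equation}\label{eq}
u(z)-\E u(z+X)=\mu u(z)-k(z),
\end{equation}
where $k(z):=\E[u(z+X);\ \omega_0\text{ is not allowed at }z]\ge0$.

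Fix a smooth, compactly supported $\beta\ge0$ whose integer translates sum to $1$. By convexity there is $L'=L+C$ such that
\[
U(x)=\sum_zu(z)\beta(L'x-z)
\]
belongs to $C_c^\infty(\Omega)$. Define $K$ from $k$ in the same way, and normalize so that $\sum u^2=L'^d$. Since $u\ge0$, we have $\|U\|_2\ge c$. We claim that
\begin{equation}\label{sob}
\|U\|_{H^\varsigma(\R^d)}\le C_\varsigma\qquad\text{for every }0<\varsigma<1 .
\end{equation}

Let $\hat u(\zeta)=\sum u(z)e^{-i\zeta\cdot z}$ and $\square=[-\pi,\pi]^d$. Multiply \eqref{eq} by $u$, sum, and use $k\ge0$ and \eqref{crude}. This gives
\[
L'^{-d}\int_\square\frac{L'^2\re\psi(\zeta)}{\log L'}\,|\hat u|^2\,d\zeta\le C .
\]
Since $X$ generates $\Z^d$, $\re\psi$ vanishes in $\square$ only at $0$. So by Proposition \ref{symbol}, $\re\psi(\zeta)\ge c|\zeta|^2\log(10/|\zeta|)$ on $\square$. Considering the cases $|L'\zeta|\le\sqrt{L'}$ and $|L'\zeta|>\sqrt{L'}$ separately, we obtain
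\[
|L'\zeta|^{2\varsigma}\le C_\varsigma\Big(1+\frac{L'^2\re\psi(\zeta)}{\log L'}\Big)\qquad(\zeta\in\square).
\]
Now $\hat U(L'\zeta)=L'^{-d}\hat u(\zeta)\hat\beta(\zeta)$, and $|\hat u|$ is periodic. The function $\hat\beta$ is a Schwartz function that vanishes on $2\pi\Z^d\setminus\{0\}$. Therefore
\[
\sum_{j\in\Z^d}\big(1+|L'(\zeta+2\pi j)|^{2\varsigma}\big)|\hat\beta(\zeta+2\pi j)|^2\le C\big(1+|L'\zeta|^{2\varsigma}\big)\qquad(\zeta\in\square).
\]
The last three displays and Parseval's identity prove \eqref{sob}.

\step{D. The boundary term.}
Let $(\lambda_j,\phi_j)$, $j\ge1$, be the Dirichlet eigenpairs, with $\lambda_1=\lambda$ and $\phi_1=\phi$. Put $\delta(x)=\operatorname{dist}(x,\R^d\setminus\Omega)$. Since $\Omega$ is convex, $\phi_j\in H^2(\Omega)\cap H^1_0(\Omega)$, and its extension by zero lies in $H^\varsigma(\R^d)$ for all $\varsigma<3/2$ \cite[Theorem 3.2.1.2, Corollary 1.4.4.5]{G}. In particular $\phi_j$ is bounded, and comparison with a quadratic barrier in a supporting strip gives $|\phi_j|\le C_j\delta$. We claim that
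\begin{equation}\label{bdry}
L'^2\langle K,\phi_j\rangle\to0\qquad\text{for each }j .
\end{equation}

There is a finite set of unit vectors $v$ such that whenever $x\in\Omega$ and $\delta(x)\le r$, one of the points $x+3rv$ lies outside $\Omega$. Also $\|U(\cdot+y)-U\|_2\le C|y|^\varsigma\|U\|_{H^\varsigma}$. With $\eps$ as in Lemma \ref{mom}, we therefore have for all $r>0$
\[
\|U1_{\{\delta\le r\}}\|_2\le Cr^{1-\eps/2},\qquad
\|\phi_j1_{\{\delta\le r\}}\|_2\le C_j\min(1,r^{3/2})\le C_jr^{1+\eps}.
\]
If a block is not allowed at $z$, then by \eqref{near} some point outside $L\Omega$ is within $CW$ of $z$ or of $z+X$. Since $W\ge1$, this gives
\[
0\le K(x)\le\E\big[U(x+X/L');\ \min\{\delta(x),\delta(x+X/L')\}\le CW/L'\big].
\]
On the event in this expectation, both distances are at most $CZ/L'$. By the Cauchy--Schwarz inequality in $x$,
\[
|\langle K,\phi_j\rangle|\le C_jL'^{-2-\eps/2}\,\E\big[Z^{1-\eps/2}W^{1+\eps}+W^{1-\eps/2}Z^{1+\eps}\big].
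\]
As $1\le W\le Z$, the expectation is at most $2\E[Z^{1+\eps}W]$, which is finite. This proves \eqref{bdry}.

\step{E. The expansion.}
Equation \eqref{eq} gives $U-\E U(\cdot+X/L')=\mu U-K$. The Fourier transform of the left side is $\psi(\xi/L')\hat U(\xi)$. Define $\rho_L$ by
\[
L'^2\psi(\xi/L')=\bar T\big(q(\xi)\log L'+\rho_L(\xi)\big).
\]
By Proposition \ref{symbol} and \eqref{hom}, $\rho_L\to\Psi$ pointwise. Moreover $|\rho_L(\xi)|\le C(1+|\xi|)^{9/4}$. For $|\xi|\le L'$ this follows from the same two facts, and for $|\xi|>L'$ it follows from $|\psi|\le2$.

Since $U\in C_c^\infty(\Omega)$, we have the exact identity $(2\pi)^{-d}\int q\,\hat U\overline{\hat\phi_j}\,d\xi=\lambda_j\langle U,\phi_j\rangle$. Pairing the equation for $U$ with $\phi_j$ and using \eqref{bdry}, we get
\begin{equation}\label{main}
\Big(\frac{L'^2\mu}{\bar T}-\lambda_j\log L'\Big)\langle U,\phi_j\rangle
=\frac1{(2\pi)^d}\int\rho_L\,\hat U\,\overline{\hat\phi_j}\,d\xi+o(1).
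\end{equation}
The right side is bounded, because $U$ is bounded in $H^{7/8}$, $\phi_j\in H^{11/8}$, and $\frac78+\frac{11}8=\frac94$.

By \eqref{sob}, every sequence $L\to\infty$ has a subsequence along which $U$ converges, in $L^2$ and weakly in $H^{7/8}$, to some $U_\infty$. This limit is nonnegative and nonzero, so $\langle U_\infty,\phi\rangle>0$. Then \eqref{main} with $j=1$ gives $L'^2\mu/\bar T=\lambda\log L'+O(1)$. For $j\ge2$ we have $\lambda_j>\lambda$, so \eqref{main} now forces $\langle U_\infty,\phi_j\rangle=0$. Thus $U_\infty$ is a positive multiple of $\phi$.

By dominated convergence, $(1+|\xi|)^{-7/8}(\rho_L-\Psi)\hat\phi\to0$ in $L^2$. We may therefore pass to the limit in \eqref{main} with $j=1$, which yields
\[
L'^2\mu/\bar T-\lambda\log L'\to b .
\]
The limit does not depend on the subsequence. Replacing $L'$ by $L$ changes the resulting expression for $\mu$ by $O(L^{-3}\log L)$. The proof is complete. \qed

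\subsection{Proof of Proposition \ref{op}}

The operator $\Lp_s$ is block triangular with respect to the classes. In Steps A--D we study the diagonal block $\Lp_{s,\C}$ of one class $\C$. Except in Step B, constants may depend on $L$ and $s$.

\step{A. Quasi-compactness.}
Let $T_n=\sum_{k<n}T\circ\sigma^k$. For $z\in\C$, let $A_n(z)$ be the event that the first $n$ blocks are allowed and $z_1,\dots,z_n\in\C$. For real $s$ put
\[
\mathcal Z_n(s)=\sum_{z\in\C}\E[e^{sT_n};A_n(z)].
\]
Let $T_n^+$ be the corresponding sum of values of $T^+$. By \eqref{cob}, $|T_n-T_n^+|\le C$ on $A_n(z)$. For words $w$ of length $n$, the functions $\omega\mapsto T_n^+(w\omega,z)$ have uniformly bounded Lipschitz constants. Hence $\|\Lp_{s,\C}^n\|\le C\mathcal Z_n(\re s)$, and for real $s$ the supremum of $\Lp^n_{s,\C}1$ is comparable to $\mathcal Z_n(s)$. So for real $s$ the spectral radius of $\Lp_{s,\C}$ is $r(s)=\lim\mathcal Z_n(s)^{1/n}$, and in general it is at most $r(\re s)$.

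Let $E_ng$ be obtained from $g$ by setting all blocks in positions $\ge n$ equal to $a_*$. Then $\Lp^n_{s,\C}E_n$ is a norm convergent sum of rank one operators, and
\[
\|\Lp^n_{s,\C}(1-E_n)\|\le C\theta^{n/2}\mathcal Z_n(\re s).
\]
The essential spectral radius is therefore at most $\theta^{1/2}r(\re s)$.

For a principal class, $\log r$ is convex, hence continuous, and its slope is at least $\tau_{\min}$. For any other class, the Cauchy--Schwarz inequality and Proposition \ref{walk} give
\begin{equation}\label{other}
r(s)\le\big((1-c)\,\E e^{2sC_1LR}\big)^{1/2}<1\qquad(0\le s\le L^{-19/10})
\end{equation}
when $L$ is large.

\step{B. Solving $r(s)=1$.}
Let $\C$ be principal. Put
\[
\hat T=\E[T\mid\omega_0],\qquad T^{(1)}=\min(\hat T,C_1LR),\qquad T^{(2)}=T-\hat T,\qquad T'=T^{(1)}+T^{(2)}.
\]
Then $T'=T$ on allowed blocks. We first show that
\begin{equation}\label{mgf}
\log\E e^{v(T_n'-n\bar T)}\le Cn\big(|v|L^{-1/2}+v^2L^{1/2}\big)\qquad(|v|\le2L^{-7/5}).
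\end{equation}

Since $\hat T\le Z+CR$, Lemma \ref{mom} gives $\hat T\in L^p$ for all $p<2$. Hence $0\le\bar T-\E T^{(1)}\le CL^{-1/2}$. Using $(T^{(1)})^2\le\hat T^{3/2}(C_1LR)^{1/2}$ and H\"older's inequality, we also get $\E[(T^{(1)})^2e^{2|v|T^{(1)}}]\le CL^{1/2}$. The variables $T^{(1)}\circ\sigma^k$ are independent, so Taylor's formula bounds $\log\E e^{2v(T^{(1)}_n-n\bar T)}$ by the right side of \eqref{mgf}.

The sum $T_n^{(2)}$ has mean zero. By Proposition \ref{ext}(c), changing one block changes it by at most $C\theta^j$, where $j$ is the distance of that position from $[0,n)$. The bounded differences inequality \cite{Mc} gives $\log\E e^{2vT_n^{(2)}}\le Cnv^2$. The Cauchy--Schwarz inequality now yields \eqref{mgf}.

Let $0\le s\le L^{-19/10}$, $\epsilon=L^{-1/2}$, $F=e^{s(T_n'-n\bar T)}$ and $A=A_n(z)$. H\"older's inequality, used twice, gives
\[
\PP(A)^{1+\epsilon}\,(\E F^{-1/\epsilon})^{-\epsilon}\le\E[F;A]\le\PP(A)^{1-\epsilon}\,(\E F^{1/\epsilon})^\epsilon .
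\]
We have $T_n'=T_n$ on $A$, and $\max_z\PP(A_n(z))^{1/n}\to1-\mu_\C$. Applying \eqref{mgf} with $v=\pm s/\epsilon$, and recalling that $\mu_\C=O(L^{-2}\log L)$, we find
\[
\log r(s)=s\bar T-\mu_\C+O(L^{-12/5}).
\]
Since $r(0)<1$, there is a unique $\gamma_\C\in(0,L^{-19/10})$ with $r(\gamma_\C)=1$, and
\begin{equation}\label{gam}
\gamma_\C=\mu_\C/\bar T+O(L^{-12/5}).
\end{equation}

\step{C. The pole at $\gamma_\C$.}
Let $s$ be real. The operator $\Lp_{s,\C}$ is positive, and its essential spectral radius is less than $r(s)$. By the Krein--Rutman theorem in the form of \cite{N}, it has a nonnegative eigenfunction $h$ with eigenvalue $r(s)$. For any such $h$, the distortion bound in Step A gives
\[
h(\omega,z)\le Ch(\omega',z)+C\theta^{n/2}r(s)^{-n}\mathcal Z_n(s).
\]
Letting $n\to\infty$, we get $h(\omega,z)\le Ch(\omega',z)$. Since $\C$ is a communicating class, $h$ is then bounded away from zero.

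Take $s=\gamma_\C$, and define the Markov operator $\mathcal Mg=h^{-1}\Lp_{s,\C}(hg)$. If $g$ is a real fixed point of $\mathcal M$, then $h\cdot(g-\inf g)$ is a nonnegative eigenfunction with infimum zero, so it vanishes. Also, the powers of $\mathcal M$ are bounded. Hence $1$ is an algebraically simple isolated eigenvalue, and the Ces\`aro means of $\mathcal M^ng$ converge uniformly to a constant $\mathfrak m(g)$. The functional $\mathfrak m$ is positive and $\mathcal M$-invariant.

The eigenvalue continues analytically near $\gamma_\C$, and it equals $r(s)$ for real $s$. Since $r'(\gamma_\C)\ge\tau_{\min}$, the resolvent $(1-\Lp_{s,\C})^{-1}$ has a simple pole at $\gamma_\C$, with principal part
\begin{equation}\label{res}
g\mapsto\frac{\mathfrak m(g/h)\,h}{r'(\gamma_\C)(\gamma_\C-s)} .
\end{equation}

Call $(\omega,z)$ a {\it survivor} if $\omega\in A_n(z)$ for all $n$. We note that
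\begin{equation}\label{supp}
\mathfrak m(g)>0\quad\text{if $g\ge0$ is Lipschitz and is positive at some survivor.}
\end{equation}
Indeed, $g$ is then bounded below on a cylinder given by an allowed word in $\C$. That word can be continued to reach any site of $\C$. So a finite sum $\sum_k\mathcal M^kg$ is bounded below everywhere.

\step{D. No other pole on the line.}
Let $s=\gamma_\C+iy$. By Step A, if $1-\Lp_{s,\C}$ is not invertible, then it has a kernel. So there is a Lipschitz $G\ne0$ with $G=\mathcal M(e^{iyT^+}G)$. We show that $y=0$.

We have $|G|\le\mathcal M|G|$, and both sides have the same value of $\mathfrak m$. By \eqref{supp}, equality holds at all survivors. Allowed preimages in $\C$ of survivors are survivors, so $|G|=\mathcal M^n|G|$ there for every $n$. Thus $|G|=\mathfrak m(|G|)$ at survivors. This constant is not zero, since $|G|\le\mathfrak m(|G|)$ everywhere.

Equality in the triangle inequality now gives $e^{iyT^+(\omega,z)}G(\omega,z)=G(\sigma\omega,z_1)$ at survivors. Put $H=Ge^{-iy\chi}$, a uniformly continuous function of the two-sided sequence. By \eqref{cob},
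\begin{equation}\label{H}
e^{iyT(\omega)}=H(\sigma\omega,z_1)/H(\omega,z)\qquad\text{at survivors.}
\end{equation}

We conclude with the classical temporal distance argument; cf.\ \cite[Chapter 6]{CM}. Fix two words $v$ and $w$ of total displacement zero, such that $w$ visits a site that $v$ does not. For large $L$ both are allowed at a site $z_*\in\C$ near the origin. For $k\ge1$, consider the two pasts $\cdots vvv$ and $\cdots vvwv^k$, and the two futures $vvv\cdots$ and $v^kwvv\cdots$. Let $\omega^{ij}$, $i,j\in\{0,1\}$, have the $i$th past and the $j$th future, and start it at $z_*$. Define
\[
\Delta_k=\lim_{n\to\infty}\sum_{i,j}(-1)^{i+j}\sum_{l=-n}^{n-1}T(\sigma^l\omega^{ij}).
\]
Apply \eqref{H} to each inner sum. The values of $H$ at time $n$ cancel in the limit between sequences with the same future. Those at time $-n$ cancel between sequences with the same past. Hence $y\Delta_k\in2\pi\Z$.

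By Proposition \ref{ext}(d), the points $x_{\omega^{ij}}$ are the corners of a quadrilateral with two stable and two unstable sides. The two stable curves have different forward itineraries, so they are disjoint. The unstable curves are disjoint for the same reason in backward time. So the quadrilateral has positive area.

The form $\varpi=\sin\vartheta\,dr$ satisfies $f^*\varpi-\varpi=\pm d\tau$ wherever $f$ is smooth, with the sign fixed by the orientation convention. Sum this identity forward along the stable sides and backward along the unstable sides. It shows that $\Delta_k$ is, up to sign, the integral of $\varpi$ around the quadrilateral. By Stokes' theorem, $|\Delta_k|$ is the integral of $\cos\vartheta\,dr\,d\vartheta$ over its interior. Thus $\Delta_k\ne0$. But $\Delta_k\to0$, since the four corners converge to one point as $k\to\infty$. Therefore $y=0$.

\step{E. Conclusion.}
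Let $\gamma_L$ be the smallest of the numbers $\gamma_\C$, and choose a principal class attaining it. Then (a) is \eqref{gam}.

By triangularity, $(1-\Lp_s)^{-1}$ is a finite sum of products of off-diagonal blocks and resolvents of diagonal blocks, taken along chains of distinct classes. A chain stays in one coset, so it contains at most one principal class. Together with \eqref{other} and Steps A, C and D, this shows that the only possible singularity in $\re s\le\gamma_L$ is a simple pole at $\gamma_L$.

For $g\ge0$ and real $s<\gamma_L$, we have $(1-\Lp_s)^{-1}g\ge(1-\Lp_{s,\C})^{-1}g$ on $\C$. Every site of $\C$ carries a survivor, so \eqref{res} and \eqref{supp} give (c). In particular the pole is present, which completes (b). \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proofs of the Theorems for the Lorentz Gas}

\subsection{Proof of Theorems 1 and 2}

Let $\mathcal F$ be the law of the lifetime under $\eta_L$, and let $\Phi(s)=\int e^{st}d\mathcal F(t)$. By Proposition \ref{ext}(b), a constant multiple of $\eta_L$ can be described as follows. Choose $\omega$ according to $\PP$. Choose, according to counting measure, the site $z$ at which the block $\omega_{-1}$ ends. Place the particle a time $u\in(0,T(\sigma^{-1}\omega)]$ before the end of that block, with $u$ distributed by Lebesgue measure. Keep it if its current flight joins two scatterers of the sample.

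Consider first the points that leave the sample before the block $\omega_{-1}$ ends. Given $\omega$, their total mass is at most $|D_L|C_1LR(\omega_{-1})$, and their lifetimes are at most $C_1LR(\omega_{-1})$. So their contribution $\Phi_0(s)$ is analytic for $\re s<c/L$.

The other points have $z\in D_L$ and $u\le T^-(\omega,z)$. Here $T^-$ is the duration of the longest final stretch of $\omega_{-1}$ whose collisions all lie in the sample. Their lifetime is $u+\Theta(x_\omega,z)$. Write $\E^-$ for integration over the past, and put
\begin{align*}
g_s(\omega,z)&=\E^-\Big[e^{s\chi(\omega,z)}\int_0^{T^-(\omega,z)}e^{su}\,du\Big],\\
l_s(g)&=\sum_{z\in D_L}\E\big[e^{sT^+(\omega,z)}g(\omega,z);\ \omega_0\text{ is not allowed at }z\big].
\end{align*}
By Proposition \ref{ext}(c) and the bound $T^-\le C_1LR(\omega_{-1})$, the function $g_s$ lies in $\B$. Both $g_s$ and the functional $l_s$ are analytic for $\re s<c/L$.

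The past and the future are independent. Using \eqref{life} and summing over the values of $N$, we obtain
\[
\text{const}\cdot\Phi(s)=\Phi_0(s)+\sum_{n\ge0}l_s(\Lp_s^ng_s)
=\Phi_0(s)+l_s\big((1-\Lp_s)^{-1}g_s\big),\qquad\re s<\gamma_L .
\]
For real $s$ all terms are nonnegative, which justifies the summation.

By Proposition \ref{op}(b), $\Phi$ extends across the line $\re s=\gamma_L$ with at most a simple pole at $\gamma_L$. This pole is present. Indeed, let $\C$ be the class in that proposition, and let $z\in\C$ be near the origin. On the event $\omega_{-1}=a_*$ we have $T^-(\omega,z)\ge\tau_{\min}$. So $g_s(\cdot,z)$ is bounded below, uniformly for real $s$ near $\gamma_L$. Also $l_s(1_\C)\ge c>0$ for such $s$, because $\Pi X$ is unbounded. By Proposition \ref{op}(c), $\Phi(s)\to\infty$ as $s\uparrow\gamma_L$. Hence $\Phi(s)\sim A/(\gamma_L-s)$ for some $A>0$.

Let $S(t)=\int_{[0,t]}e^{(\gamma_L+1)u}d\mathcal F(u)$. This function is nondecreasing, and its Laplace--Stieltjes transform is $w\mapsto\Phi(\gamma_L+1-w)$. The transform converges for $\re w>1$, and after subtraction of $A/(w-1)$ it extends continuously to $\re w\ge1$. By the Wiener--Ikehara theorem \cite[Sect.~III.4]{Ko}, $S(t)\sim Ae^t$. Integrating by parts,
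\[
P_L(t)=\int_{(t,\infty)}e^{-(\gamma_L+1)u}\,dS(u)\sim\frac A{\gamma_L}\,e^{-\gamma_Lt}.
\]
This proves Theorem 1. Theorem 2 follows from Propositions \ref{symbol}, \ref{walk} and \ref{op}(a). \qed

\subsection{Proof of Corollary \ref{wall} and of formula \eqref{slab}}

For a suitable $C$, the sample of size $L-C$ lies in $\Pi^{-1}(L\Omega)$, and by convexity so do the flights within it. Hence $\tilde P_L(t)\ge cP_{L-C}(t)$, with $c$ depending on $L$ and on the density.

Conversely, a particle that stays in $\Pi^{-1}(L\Omega)$ meets only scatterers of the sample of size $L+C$, and it collides at least once in every time interval of length $CL$. So $\tilde P_L(t)$ is at most a constant times $\sum_z\nu(\Theta(\cdot,z)>t-3CL)$, where $\Theta$ refers to that sample. Every flight lasts at least $\tau_{\min}$, so this sum is at most a constant times $P_{L+C}(t-3CL-\tau_{\min})$.

The two limits in the corollary therefore lie between $\gamma_{L+C}$ and $\gamma_{L-C}$. Theorem 2 completes the proof.

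For \eqref{slab}, take $\Omega=(-\frac12,\frac12)$, so that $\phi=\sqrt2\cos\pi x$ and $\lambda=\pi^2\,n\cdot\D n$. The function $g=\phi'/\pi$ has unit norm. Its autocorrelation is $(1-x)\cos\pi x-\pi^{-1}\sin\pi x$ for $0\le x\le1$, and zero for $x>1$. The identity $\log|\xi|=-\gamma_E+\int_0^\infty(1_{\{x<1\}}-\cos\xi x)\,dx/x$ then gives
\[
\frac1{2\pi}\int\log|\xi|\,|\hat g(\xi)|^2\,d\xi=\log\pi-\operatorname{Ci}(\pi)+\frac{\operatorname{Si}(\pi)}\pi .
\]
Since $\Psi(\xi n)=\xi^2(\Psi(n)-n\cdot\D n\log|\xi|)$ for real $\xi$, formula \eqref{slab} follows.

\subsection{Proof of Theorem 3}

Let $F(t)$ be the probability of staying in $S$ without a collision up to time $t$. In an empty strip of width $\delta$, the phase points that stay for time $t$ have measure
\[
\frac1{2\pi}\int_0^{2\pi}(\delta-t|\sin\vartheta|)_+\,d\vartheta\sim\frac{\delta^2}{\pi t}
\]
per unit length. By (G1), for large $t$ every trajectory counted by $F(t)$ spends the time interval $[C,t-C]$ in one of the $m$ strips in the theorem. Since Liouville measure is invariant,
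\[
tF(t)\to\frac{\delta_1^2+\dots+\delta_m^2}{\pi a_S}.
\]

Fix $\epsilon>0$. Then $F(t)\le P_S(t)\le F((1-\epsilon)t)+P'(t)$, where $P'(t)$ accounts for the survivors that collide before time $(1-\epsilon)t$. It suffices to show that $P'(t)=o(1/t)$ for each $\epsilon$.

Let $V$ be the line normal to $S$. The scatterers that meet $S$ occupy finitely many sites $z$. Decomposing according to the first collision,
\begin{equation}\label{Pp}
P'(t)\le C\sum_z\int_{G_z}\min\{\tau(f^{-1}x),t\}\,d\nu(x),
\end{equation}
where $G_z$ is the set of $x$ such that the orbit of $(x,z)$ stays in $S$ for time $\epsilon t$.

The variable $\Pi X$ is not identically zero, so the number of blocks that the walk spends in this finite set of sites has an exponential tail. The same is true of $R$. By Proposition \ref{ext}(b), the number of collisions before leaving $S$ then has an exponential tail under $\nu$. Choose $A$ so that it exceeds $A\log t$ with probability $O(t^{-3})$. That event contributes $O(t^{-2})$ to \eqref{Pp}. The rest of $G_z$ lies in
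\[
E_t=\Big\{x:\ \tau(f^jx)\ge\frac{\epsilon t}{1+A\log t}\ \text{ for some }0\le j\le A\log t\Big\}.
\]
By Lemma \ref{tail}, $\nu(E_t)=O(t^{-2}\log^3t)$. So the part of $E_t$ where $\tau\circ f^{-1}\le t^{0.99}$ contributes $O(t^{-1.01}\log^3t)$.

On the remaining part of $E_t$ there are two distinct flights longer than $t^{0.99}$, at most $1+A\log t$ collisions apart. The probability that the larger of their two values of $|\kappa|$ exceeds $t^{1.05}$ is $O(t^{-2.1}\log t)$. Otherwise the smaller value exceeds the $9/10$ power of the larger, and (G2) bounds the probability by $O(t^{-0.99(2+1/45)}\log t)$. Since $0.99(2+1/45)>2$, both probabilities are $o(t^{-2})$. The integrand in \eqref{Pp} is at most $t$, so this part also contributes $o(1/t)$.

Letting $\epsilon\to0$ completes the proof of Theorem 3. \qed

\small
\begin{thebibliography}{CGLS}

\bibitem[B]{B} P. Bleher, Statistical properties of two-dimensional periodic Lorentz gas with infinite horizon, J. Stat. Phys. 66 (1992), 315--373.

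\bibitem[Ca]{Ca} G. Canestrari, Linear response for Sinai billiards with small holes, arXiv:2604.19671.

\bibitem[CW]{CW} H. Chen and T. Weth, The Dirichlet problem for the logarithmic Laplacian, Comm. Partial Differential Equations 44 (2019).

\bibitem[C]{C} N. Chernov, Decay of correlations and dispersing billiards, J. Stat. Phys. 94 (1999), 513--556.

\bibitem[CD]{CD} N. Chernov and D. Dolgopyat, Anomalous current in periodic Lorentz gases with infinite horizon, Russian Math. Surveys 64 (2009), 651--699.

\bibitem[CM]{CM} N. Chernov and R. Markarian, {\it Chaotic Billiards}, Amer. Math. Soc., 2006.

\bibitem[CGLS]{CGLS} G. Cristadoro, T. Gilbert, M. Lenci and D. P. Sanders, Measuring logarithmic corrections to normal diffusion in infinite-horizon billiards, Phys. Rev. E 90 (2014); arXiv:1405.0975.

\bibitem[De]{De} M. Demers, Escape rates and physical measures for the infinite horizon Lorentz gas with holes, Dyn. Syst. 28 (2013).

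\bibitem[DL]{DL} M. Demers and C. Liverani, Projective cones for sequential dispersing billiards, Comm. Math. Phys. 401 (2023).

\bibitem[DWY]{DWY} M. Demers, P. Wright and L.-S. Young, Escape rates and physically relevant measures for billiards with small holes, Comm. Math. Phys. 294 (2010), 353--388.

\bibitem[D]{D} C. P. Dettmann, Diffusion in the Lorentz gas, Commun. Theor. Phys. 62 (2014), 521--540; arXiv:1402.7010.

\bibitem[DG]{DG} C. P. Dettmann and O. Georgiou, Survival probability for the stadium billiard, Physica D 238 (2009).

\bibitem[DN]{DN} D. Dolgopyat and P. N\'andori, Nonequilibrium density profiles in Lorentz tubes with thermostated boundaries, Comm. Pure Appl. Math. 69 (2016).

\bibitem[GN]{GN} P. Gaspard and G. Nicolis, Transport properties, Lyapunov exponents, and entropy per unit time, Phys. Rev. Lett. 65 (1990), 1693--1696.

\bibitem[G]{G} P. Grisvard, {\it Elliptic Problems in Nonsmooth Domains}, Pitman, 1985.

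\bibitem[Ka]{Ka} O. Kallenberg, {\it Foundations of Modern Probability}, 2nd ed., Springer, 2002.

\bibitem[K]{K} A. Korepanov, Rates in almost sure invariance principle for dynamical systems with some hyperbolicity, Comm. Math. Phys. 363 (2018); arXiv:1703.09176.

\bibitem[Ko]{Ko} J. Korevaar, {\it Tauberian Theory}, Springer, 2004.

\bibitem[La]{La} S. Lalley, Renewal theorems in symbolic dynamics, with applications to geodesic flows, noneuclidean tessellations and their fractal limits, Acta Math. 163 (1989), 1--55.

\bibitem[LL]{LL} H. Larralde, F. Leyvraz, G. Mart\'inez-Mekler, R. Rechtman and S. Ruffo, Transmission and scattering of a Lorentz gas on a slab, Phys. Rev. E 58 (1998); arXiv:cond-mat/9804289.

\bibitem[Mc]{Mc} C. McDiarmid, On the method of bounded differences, in {\it Surveys in Combinatorics}, Cambridge Univ. Press, 1989, 148--188.

\bibitem[MPT]{MPT} I. Melbourne, F. P\`ene and D. Terhesiu, Local large deviations for periodic infinite horizon Lorentz gases, J. Anal. Math. 152 (2024); arXiv:2108.13748.

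\bibitem[Mo]{Mo} A. A. Mogul'skii, Small deviations in a space of trajectories, Theory Probab. Appl. 19 (1974).

\bibitem[N]{N} R. Nussbaum, Eigenvectors of nonlinear positive operators and the linear Krein--Rutman theorem, in {\it Fixed Point Theory}, Lecture Notes in Math. 886, Springer, 1981, 309--330.

\bibitem[PP]{PP} W. Parry and M. Pollicott, Zeta functions and the periodic orbit structure of hyperbolic dynamics, Ast\'erisque 187--188 (1990).

\bibitem[PT]{PT} F. P\`ene and D. Terhesiu, Sharp error term in local limit theorems and mixing for Lorentz gases with infinite horizon, Comm. Math. Phys. 382 (2021); arXiv:2001.02270.

\bibitem[SV]{SV} D. Sz\'asz and T. Varj\'u, Limit laws and recurrence for the planar Lorentz process with infinite horizon, J. Stat. Phys. 129 (2007), 59--80.

\bibitem[Y]{Y} L.-S. Young, Statistical properties of dynamical systems with some hyperbolicity, Ann. of Math. 147 (1998), 585--650.

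\bibitem[Z]{Z} R. Zweim\"uller, Measure preserving transformations similar to Markov shifts, Israel J. Math. 173 (2009).

\end{thebibliography}

\end{document}
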